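# The minimax radius of every Gaussian cone testing problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax radius for testing between any two nested convex cones in Gaussian noise, within a factor 4 and uniformly in the error level. This answers a question of Wei, Wainwright and Guntuboyina. The main step shows that, for arbitrary hypotheses, the second-moment lower bound is tight up to a factor √2 in signal strength, and that √2 is best possible. This removes the regularity conditions from a recent theorem of Abdalla, Paouris and Vershynin. It also gives the exact squared radius, of order $d/\log^3 d$, for testing nonpositivity and monotonicity. Finally, we determine the radius of the likelihood ratio test for all non-oblique pairs. This corrects the main theorem of Wei, Wainwright and Guntuboyina, which can fail when the null cone is not a subspace.

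## 1. Setting and previous results

We observe $y=\theta+\sigma g$ with $g\sim N(0,I_d)$. For nonempty $\Theta_0,\Theta_1\subset\mathbb R^d$, a test $\varphi$ has errors
$$\alpha=\sup_{\theta\in\Theta_0}\mathbb E_\theta\varphi,\qquad \beta=\sup_{\theta\in\Theta_1}\mathbb E_\theta(1-\varphi).$$
For closed convex cones $C_1\subsetneq C_2$, we test $C_1$ against
$$\Theta(\varepsilon)=\{\theta\in C_2:\operatorname{dist}(\theta,C_1)\ge\varepsilon\}.$$
The *minimax radius* is $\varepsilon_{\rm opt}(\rho)=\inf\{\varepsilon:\inf_\varphi(\alpha+\beta)\le\rho\}$. The radius $\varepsilon_{\rm GLR}(\rho)$ of the generalized likelihood ratio test (GLRT) is defined in the same way, allowing only the tests $\mathbf 1\{T\ge b\}$, where
$$T(y)=\operatorname{dist}^2(y,C_1)-\operatorname{dist}^2(y,C_2).$$
Both radii are proportional to $\sigma$.

Write $\Pi_A$ for projection onto $A$, and $A^*$ for the polar cone. Put $K=C_2\cap C_1^*$ and $S=K\cap\mathbb S^{d-1}$. The pair is *non-oblique* if $\Pi_{C_1}=\Pi_{C_1}\Pi_{C_2}$. Unsubscripted $c,C$ denote universal positive constants.

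The best previous results are as follows.

**The GLRT.** Theorem 1 of Wei, Wainwright and Guntuboyina [WWG] states that, for non-oblique pairs and fixed small $\rho$,
$$\varepsilon_{\rm GLR}^2\asymp_\rho\sigma^2\min\Big\{w,\ \frac{w^2}{\inf_{u\in S}\langle u,\mathbb E\Pi_Kg\rangle^2}\Big\},\qquad w=\mathbb E\|\Pi_Kg\|.\tag{1}$$
Han, Sen and Shen [HSS] obtained the asymptotic power of the GLRT when the null is a point or a subspace.

**The minimax radius for cones.** Theorem 2 of [WWG] bounds $\varepsilon_{\rm opt}^2$ from below by the right side of (1), with a supremum replacing the infimum. That bound can be too small by a factor $\sqrt d$. The authors ask for a bound that is sharp for all cones.

**Simple nulls.** Neykov [N] found the minimax radius for quadratically convex orthosymmetric constraints. For an arbitrary $S\subset\mathbb S^{d-1}$, Abdalla, Paouris and Vershynin [APV] study the infimum $r_{\rm det}(S)$ of those $\varepsilon$ for which $\{0\}$ can be tested against $\varepsilon S$ with $\sigma=1$ and $\alpha,\beta\le0.1$. They introduce
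$$\kappa(S)=\inf_\mu\|\langle u,u'\rangle\|_{\psi_1},$$
where $u,u'$ are independent with law $\mu$ on $S$. They prove $r_{\rm det}(S)\gtrsim\kappa(S)^{-1/2}$ by the second-moment method [IS]. They prove the converse under a regularity condition which ensures that a coordinate-counting test succeeds.

**Composite nulls.** Blanchard, Carpentier and Gutzeit [BCG] ask for a description of the radius for a general convex null. For the orthant, building on [JN], they place $\varepsilon_{\rm opt}^2/\sigma^2$ between the orders $d/\log^3d$ and $d$.

## 2. Results

Let $Z=(g+ig')/\sqrt2$, where $g'$ is an independent copy of $g$. For an entire function $F$ on $\mathbb C^d$ and $\theta\in\mathbb R^d$, the Bargmann–Fock norm [B] centred at $\theta$ is given by
$$\|F\|_\theta^2=\sum_{\nu\in\mathbb N^d}\frac{|\partial^\nu F(\theta)|^2}{\nu!}=\mathbb E|F(\theta+Z)|^2 .$$
All entire functions below are real on $\mathbb R^d$. Define
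$$Q(\Theta_0,\Theta_1)=\sup\big\{t^2:\ t\ge0,\ F\text{ entire},\ F\ge t\text{ on }\Theta_1,\ \|F\|_\theta\le1\text{ for all }\theta\in\Theta_0\big\}.$$
For a nonempty compact $S\subset\mathbb S^{d-1}$, define the minimal energy
$$\mathcal E_S(\varepsilon)=\min_\mu\iint e^{\varepsilon^2\langle u,u'\rangle}\,d\mu(u)\,d\mu(u'),$$
the minimum being over probability measures on $S$.

**Theorem 1 (minimax radius).** Let $C_1\subsetneq C_2$ be any closed convex cones, oblique or not. Put
$$r(\rho)=\inf\{\varepsilon>0:Q(C_1,\Theta(\varepsilon))\ge1/\rho\}.$$
Then, for every $\rho\in(0,1/2]$,
$$\sigma\,r(\rho)\le\varepsilon_{\rm opt}(\rho)\le4\sigma\,r(\rho).$$
If $C_1$ is a subspace, then $Q(C_1,\Theta(\varepsilon))=\mathcal E_S(\varepsilon)$ with $S=K\cap\mathbb S^{d-1}$.

This follows from a statement that assumes nothing about the hypotheses.

**Theorem 2 (the second-moment bound is always tight).** Let $\Theta_0,\Theta_1\subset\mathbb R^d$ be nonempty, and let $Q=Q(\Theta_0,\Theta_1)$.

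(a) If $\sigma=1$, every test satisfies $(1-\beta)^2\le\alpha Q$.

(b) If $\sigma<1/\sqrt2$, then for each $a\in(0,1)$ there is a test with
$$\alpha\le a,\qquad \beta\le(aQ)^{-\gamma},\qquad\text{where }\gamma=\frac1{2\sigma^2}-1.$$

(c) The constant $1/\sqrt2$ is optimal. For each $\sigma>1/\sqrt2$ there is a sequence of problems with $Q\to\infty$ and $\inf_\varphi(\alpha+\beta)\to1$.

We normalize $\|X\|_{\psi_1}=\inf\{s>0:\mathbb Ee^{|X|/s}\le2\}$. This agrees with the norm in [APV] up to universal constants.

**Corollary 3.** For every nonempty compact $S\subset\mathbb S^{d-1}$,
$$1/\kappa(S)\le r_{\rm det}(S)^2\le56/\kappa(S).$$
In the cone problem with a subspace null, $\sigma^2/\kappa(S)\le\varepsilon_{\rm opt}^2(1/2)\le32\sigma^2/\kappa(S)$.

Theorem 1 also closes the gap in [BCG].

**Theorem 4.** Let $d\ge2$ and $C_2=\mathbb R^d$. Let $C_1$ be either $(-\infty,0]^d$ or the monotone cone $M_d=\{\theta_1\le\dots\le\theta_d\}$. For each $\rho\in(0,1/2]$,
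$$\varepsilon_{\rm opt}^2(\rho)\asymp_\rho\frac{\sigma^2d}{\log^3(ed)}.$$

We now turn to the GLRT. Let $\delta(A)=\mathbb E\|\Pi_Ag\|^2$ and $\ell=\log(1/\rho)$. For $u\in S$, define
$$K_u=K\cap(C_1\cap u^\perp)^\perp,\qquad m_u=\langle u,\mathbb E\Pi_{K_u}g\rangle,$$
$$D_u=\delta(K)-\delta(K_u)+\sqrt{\ell\,\delta(K)}+\ell .$$
Here $u\in K_u$, and $m_u\ge0$ because $\langle u,\Pi_{K_u}g\rangle\ge\langle u,g\rangle$.

**Theorem 5 (GLRT radius).** For every non-oblique pair and every $\rho\in(0,1/2]$,
$$\varepsilon_{\rm GLR}(\rho)\asymp\sigma\sup_{u\in S}\frac{D_u}{m_u+\sqrt{D_u}} .$$
The implied constants are universal; in particular, they do not depend on $\rho$.

If $C_1$ is a subspace, then $K_u=K$. Theorem 5 then recovers (1) and adds the sharp dependence on $\rho$.

For other nulls, (1) can be false. Take the non-oblique pair $C_1=(-\infty,0]^d$, $C_2=\mathbb R^d$. Then $K=[0,\infty)^d$, and (1) predicts $\sigma^2\sqrt d$. But $\delta(K)=d/2$ and $K_{e_1}$ is a ray, so Theorem 5 gives
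$$\varepsilon_{\rm GLR}^2\asymp\sigma^2(d+\ell).$$
The reduction to the pair $(\{0\},K)$ in [WWG] preserves the statistic but discards some alternatives. The term $\delta(K)-\delta(K_u)$ accounts for them.

The same GLRT rate holds for $(M_d,\mathbb R^d)$. There $K_u$ is a ray for $u=(e_1-e_2)/\sqrt2$, and $K$ contains an orthant of dimension $\lfloor d/2\rfloor$. So in both problems of Theorem 4 the GLRT loses exactly a factor of order $\log^3d$ in squared radius.

For oblique pairs, no formula like (1) exists, because the radii at two fixed error levels need not be comparable.

**Proposition 6.** For each $\rho\in(0,1/2]$ there is $\rho'>0$ such that, for all large $d$, some pair of closed convex cones in $\mathbb R^d$ satisfies
$$\varepsilon_{\rm GLR}(\rho)\le C\sigma/\rho^2,\qquad\varepsilon_{\rm GLR}(\rho')\ge\sigma\sqrt d/20.$$

The formulas in Theorem 1 are variational. We do not give a covering-number description of $\kappa(S)$, and we do not claim that the optimal test can be computed efficiently in general.

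## 3. Proof of Theorem 2(a) and (b)

Cauchy–Schwarz applied to the Taylor series gives $|F(\theta+z)|\le\|F\|_\theta e^{\|z\|^2/2}$. Together with the choice $F=1$, this shows
$$1\le Q\le\exp\big(\operatorname{dist}^2(\Theta_0,\Theta_1)\big).\tag{2}$$
It also shows, by Montel's theorem and Fatou's lemma, that the supremum defining $Q$ is attained.

**(a)** The power function of a test $\varphi$ extends to the entire function
$$F(z)=(2\pi)^{-d/2}\int\varphi(x)\exp\Big(-\tfrac12\sum_j(x_j-z_j)^2\Big)dx .$$
We have $\partial^\nu F(\theta)=\mathbb E[\varphi(\theta+g)\mathrm{He}_\nu(g)]$, where the Hermite polynomials $\mathrm{He}_\nu/\sqrt{\nu!}$ are orthonormal. Bessel's inequality gives $\|F\|_\theta^2\le\mathbb E_\theta\varphi^2\le\alpha$ for $\theta\in\Theta_0$. Since $F\ge1-\beta$ on $\Theta_1$, the claim follows.

**(b)** Choose $F$ with $F\ge\sqrt Q$ on $\Theta_1$ and $\|F\|_\theta\le1$ on $\Theta_0$. We have no variance bound under the alternative, and use subharmonicity in its place.

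Let $\tau^2=\frac12-\sigma^2$ and $W=\tau g_1+ig_2/\sqrt2$, where $g_1,g_2$ are new independent standard Gaussian vectors. Define
$$R(x)=\mathbb E_W|F(x+W)|^2,\qquad\varphi(y)=\mathbf 1\{R(y)>1/a\}.$$
Under $\mathbb P_\theta$, the vector $y+W$ has the law of $\theta+Z$. Hence $\mathbb E_\theta R(y)=\|F\|_\theta^2$, and Markov's inequality gives $\alpha\le a$.

Fix $\theta\in\Theta_1$. Let $A=\{R\le1/a\}$ and $p=\mathbb P_\theta(y\in A)$. We may assume $p>0$. For $\eta>0$, put $f=\log(\eta+|F|^2)$. We combine three inequalities.

First, $\zeta\mapsto\log|F(\theta+\zeta z)|^2$ is subharmonic for each $z$, and $e^{is}Z$ has the same law as $Z$ for real $s$. Therefore
$$\log Q\le\log F(\theta)^2\le\mathbb Ef(\theta+Z).\tag{3}$$

Second, for $x,x'\in\mathbb R^d$, the Kullback–Leibler divergence between the laws of $x+W$ and $x'+W$ is $\|x-x'\|^2/(2\tau^2)$. The entropy inequality $\mathbb E_Pf\le\log\mathbb E_{P'}e^f+\mathrm{KL}(P\|P')$ therefore gives
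$$\mathbb E_Wf(x+W)\le\log(\eta+R(x'))+\frac{\|x-x'\|^2}{2\tau^2}.\tag{4}$$
This is the Gaussian case of Wang's log-Harnack inequality.

Third, Talagrand's transport inequality [T] states that $W_2^2(P',P)\le2\sigma^2\mathrm{KL}(P'\|P)$ for $P=N(\theta,\sigma^2I)$ and every $P'$. As in Marton's concentration argument, apply it to $P'=P(\cdot\mid A)$. We obtain a coupling with $Y\sim P$, with $Y'\in A$ almost surely, and with
$$\mathbb E\|Y-Y'\|^2\le2\sigma^2\log(1/p).$$

Substitute $(Y,Y')$ for $(x,x')$ in (4), take expectations, and use (3):
$$\log Q\le\log(\eta+1/a)+\frac{\sigma^2}{\tau^2}\log\frac1p .$$
Let $\eta\to0$. Since $\tau^2/\sigma^2=\gamma$, we get $p\le(aQ)^{-\gamma}$. ∎

## 4. Proofs of Theorem 1, Theorem 2(c) and Corollary 3

**Lemma 7.** For every integer $n\ge1$, $Q(\sqrt n\,\Theta_0,\sqrt n\,\Theta_1)\ge Q(\Theta_0,\Theta_1)^n$.

*Proof.* Replace $F$ by $z\mapsto F(z/\sqrt n)^n$. It suffices to show
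$$\mathbb E|F(\theta+Z/\sqrt n)|^{2n}\le\|F\|_\theta^{2n}.$$
This is a case of Janson's hypercontractivity [J], and it has a short direct proof.

Take independent copies $Z_1,\dots,Z_n$ of $Z$. Their average $X$ has the law of $Z/\sqrt n$. The family $(Z_j-X)_j$ is independent of $X$, and its law is invariant under a common phase. By the mean value property,
$$F(\theta+X)^n=\frac1{2\pi}\int_0^{2\pi}\prod_{j=1}^nF\big(\theta+X+e^{is}(Z_j-X)\big)\,ds .$$
Cauchy–Schwarz now gives $\mathbb E|F(\theta+X)|^{2n}\le\mathbb E\prod_j|F(\theta+Z_j)|^2=\|F\|_\theta^{2n}$. ∎

**Lemma 8.** For nonempty compact $S\subset\mathbb S^{d-1}$, we have $Q(\{0\},\varepsilon S)=\mathcal E_S(\varepsilon)$.

*Proof.* Let $G_\mu(z)=\int\exp(\varepsilon\sum_ju_jz_j)\,d\mu(u)$. In the real Hilbert space with norm $\|\cdot\|_0$, Taylor's formula gives
$$\langle F,G_\mu\rangle=\int F(\varepsilon u)\,d\mu(u).$$
In particular, $\|G_\mu\|_0^2$ is the energy of $\mu$. If $\|F\|_0\le1$ and $F\ge t$ on $\varepsilon S$, then $t\le\|G_\mu\|_0$ for every $\mu$. Hence $Q\le\mathcal E_S(\varepsilon)$.

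Conversely, let $G=G_\mu$ for a minimizing $\mu$, which exists by weak compactness. Perturbing $\mu$ towards the point mass at $u$ gives the usual equilibrium condition
$$G(\varepsilon u)\ge\|G\|_0^2\qquad(u\in S).\tag{5}$$
The choice $F=G/\|G\|_0$ then shows $Q\ge\mathcal E_S(\varepsilon)$. ∎

**Proof of Theorem 1.** Write $Q(\varepsilon)=Q(C_1,\Theta(\varepsilon))$. This is nondecreasing in $\varepsilon$.

*Lower bound.* Let $\sigma=1$, and suppose $\inf_\varphi(\alpha+\beta)\le\rho$ at separation $\varepsilon$. Passing to a limit in Theorem 2(a), we find numbers $\alpha,\beta\ge0$ with $\alpha+\beta\le\rho$ and $(1-\beta)^2\le\alpha Q(\varepsilon)$. Since $\rho\le1/2$,
$$\alpha\le\rho-\beta\le\rho(1-\beta)^2.$$
Hence $Q(\varepsilon)\ge1/\rho$, and so $\varepsilon\ge r(\rho)$.

*Upper bound.* Let $\varepsilon>r(\rho)$. Since $2C_1=C_1$ and $2\Theta(\varepsilon)=\Theta(2\varepsilon)$, Lemma 7 gives $Q(2\varepsilon)\ge\rho^{-4}$. Apply Theorem 2(b) with $\sigma=1/2$ and $a=\rho^2$. Then $\gamma=1$, and $\alpha+\beta\le2\rho^2\le\rho$. Thus $\varepsilon_{\rm opt}\le2r(\rho)$ when $\sigma=1/2$, and scaling gives the claim.

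*Subspace null.* In this case $\Theta(\varepsilon)=C_1+\{tu:t\ge\varepsilon,\ u\in S\}$. Lemma 8 and inclusion give $Q(\varepsilon)\le\mathcal E_S(\varepsilon)$.

The function $G$ in (5) is invariant under translation by $C_1$, so $\|G\|_\theta=\|G\|_0$ for $\theta\in C_1$. It is convex on $\mathbb R^d$, and $G(0)=1\le\|G\|_0^2\le G(\varepsilon u)$. Hence $G(tu)\ge G(\varepsilon u)$ for $t\ge\varepsilon$. So $G\ge\|G\|_0^2$ on all of $\Theta(\varepsilon)$, which gives $Q(\varepsilon)\ge\mathcal E_S(\varepsilon)$. ∎

The same two arguments apply to arbitrary sets $\Theta_0,\Theta_1$. Total error $\rho$ is impossible at $\sigma=1$ if $Q<1/\rho$, and achievable at $\sigma=1/4$ if $Q\ge1/\rho$.

**Proof of Theorem 2(c).** We use the classical one-spike problem. Choose $1<q<2\sigma^2$. Let $\Theta_0=\{0\}$ and $\Theta_1=\{\sqrt{q\log d}\,e_j:j\le d\}$. Weights $\mu_j$ have energy $1+(d^q-1)\sum_j\mu_j^2\ge d^{q-1}$. So $Q\to\infty$ by Lemma 8.

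At noise level $\sigma$, the likelihood ratio of the uniform mixture is, under the null,
$$\Lambda=\frac1d\sum_je^{mg_j-m^2/2},\qquad m^2=\frac{q\log d}{\sigma^2}.$$
Choose $p\in(1,2]$ with $pq<2\sigma^2$. The von Bahr–Esseen inequality states that $\mathbb E|\sum X_j|^p\le2\sum\mathbb E|X_j|^p$ for independent centred variables. It gives
$$\mathbb E|\Lambda-1|^p\le4d^{1-p}e^{p(p-1)m^2/2}\to0 .$$
So the total variation distance between the null and the mixture tends to zero. ∎

**Proof of Corollary 3.** Let $X=\langle u,u'\rangle$. All moments $\mathbb EX^k=\|\mathbb Eu^{\otimes k}\|^2$ are nonnegative. Hence $\mathcal E_S$ is nondecreasing, and for $\lambda\ge0$,
$$\mathbb Ee^{\lambda X}\le\mathbb Ee^{\lambda|X|}\le2\,\mathbb Ee^{\lambda X}.$$

Put $r_0=\inf\{\varepsilon:\mathcal E_S(\varepsilon)\ge2\}$. If $\lambda<1/\kappa(S)$, the first inequality gives $\mathcal E_S(\sqrt\lambda)<2$. If $\lambda<r_0^2$, the second gives a measure with $\mathbb Ee^{\lambda|X|}<4$, and hence $\mathbb Ee^{\lambda|X|/2}<2$. Therefore
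$$1/\kappa(S)\le r_0^2\le2/\kappa(S).$$
The statement about cones now follows from Theorem 1.

By Theorem 2(a) and Lemma 8, errors $\alpha,\beta\le0.1$ force $\mathcal E_S(\varepsilon)\ge8.1$. So $r_{\rm det}\ge r_0$. If $\varepsilon>r_0$, Lemma 7 gives $Q(\{0\},\sqrt7\varepsilon S)\ge128$. Theorem 2(b), with $\sigma=1/2$ and $a=0.1$, then gives both errors at most $0.1$. After rescaling, $r_{\rm det}\le2\sqrt7\,r_0$. ∎

## 5. Proof of Theorem 4

Put $f(n)=n/\log^3(en)$. For $1\le m\le n$,
$$f(m)\le\frac mn\Big(1+\log\frac nm\Big)^3f(n)\le C\Big(\frac mn\Big)^{7/8}f(n).\tag{6}$$

Call an entire function $H$ a *majorant of cost $b$* for a cone $A\subset\mathbb R^n$ if $H\ge\operatorname{dist}^2(\cdot,A)$ on $\mathbb R^n$ and $\|H\|_\theta\le b$ for all $\theta\in A$. A majorant of cost $b$ for $C_1$ gives $Q(\varepsilon)\ge\varepsilon^4/b^2$. Theorem 1 then yields
$$\varepsilon_{\rm opt}^2\le16\sigma^2b/\sqrt\rho.$$
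For the upper bounds it therefore suffices to find majorants of cost $Cf(n)$.

**The orthant.** We use an entire analogue of the Chebyshev polynomials that underlie the moment matching in [JN]. Define
$$h(z)=1+\cosh\sqrt{z/\eta}=2+\sum_{k\ge1}\frac{(z/\eta)^k}{(2k)!},\qquad\text{where }\tfrac32\eta^{-2/3}=\log(en).$$
Then $h(x)\ge x_+^2/(24\eta^2)$ for all real $x$, and $0\le h(x)\le2$ for $x\le0$.

Let $x\le0$ and $z\in\mathbb C$. The identity $(\operatorname{Re}\sqrt\omega)^2=(|\omega|+\operatorname{Re}\omega)/2$ gives $|\operatorname{Re}\sqrt{x+z}|\le\sqrt{|z|}$. By Young's inequality,
$$|h(x+z)|^2\le4\exp\big(2\sqrt{|z|/\eta}\big)\le4\exp\big(\tfrac12|z|^2+\tfrac32\eta^{-2/3}\big).$$
Each coordinate of $Z$ satisfies $\mathbb Ee^{|Z_j|^2/2}=2$, so $\mathbb E|h(x+Z_j)|^2\le8en$. Also $\mathbb Eh(x+Z_j)=h(x)$ by the mean value property. By independence, for $\theta\in(-\infty,0]^n$,
$$\mathbb E\Big|\sum_{j=1}^nh(\theta_j+Z_j)\Big|^2\le4n^2+8en^2 .$$
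Thus $24\eta^2\sum_jh(z_j)$ is a majorant for $(-\infty,0]^n$ of cost $C\eta^2n\le Cf(n)$.

**The monotone cone.** Let $m=\lfloor n/16\rfloor$. Split $\{1,\dots,n\}$ into consecutive blocks $I_1,\dots,I_m$ of length 16 and a remainder $I_{m+1}$. All other $I_k$ are empty.

For $x\in\mathbb R^n$ and $k\le m$, let $t_k$ be the mean of $x$ on $I_k$. Put $Px=4t$, so that $P$ has orthonormal rows. Put $v_i=(x_i-x_{i+1})_+$ for $i<n$, and $v_n=0$. We claim that
$$\operatorname{dist}(x,M_n)\le2\operatorname{dist}(Px,M_m)+96\|v\|,\tag{7}$$
where the first term is zero if $m=0$.

Let $a=\Pi_{M_m}t$ and $\xi=t-a$. Set $a_k=-\infty$ for $k<1$ and $a_k=+\infty$ for $k>m$, with $\xi_k=0$ in both cases. Let $V_k$ be the sum of $v_i$ over $I_{k-1}\cup I_k\cup I_{k+1}$. Cauchy–Schwarz gives $\|V\|\le12\|v\|$. For $j\le i$ in this union of three blocks, $x_j\le x_i+V_k$.

For $i\in I_k$, let $x'_i$ be the point of $[a_{k-1},a_{k+1}]$ nearest to $x_i$. We have $x_i\ge t_{k-1}-V_k$ and $x_i\le t_{k+1}+V_k$ whenever these means are defined. Hence
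$$|x_i'-x_i|\le V_k+|\xi_{k-1}|+|\xi_{k+1}|.$$

Now let $j\le i$. If $j$ lies before $I_{k-1}$, then $x_j'\le a_{k-1}\le x_i'$. Otherwise $x_j'\le x_i'+V_k$, because clipping is 1-Lipschitz and is nondecreasing in both the point and the endpoints. So the monotone vector $x_i''=\max_{j\le i}x_j'$ satisfies
$$|x_i''-x_i|\le2V_k+|\xi_{k-1}|+|\xi_{k+1}|.$$
Each block has at most 16 elements, so $\|x''-x\|\le8\|V\|+8\|\xi\|$. Since $4\|\xi\|=\operatorname{dist}(Px,M_m)$, this proves (7).

Let $P_1$ and $P_2$ have rows $(e_i-e_{i+1})/\sqrt2$ for odd and even $i$ respectively. Each has orthonormal rows and maps $M_n$ into the negative orthant. Moreover,
$$\|v\|^2=2\|(P_1x)_+\|^2+2\|(P_2x)_+\|^2,\qquad PM_n\subset M_m .$$
For any real matrix $O$ with orthonormal rows, $\|H\circ O\|_\theta=\|H\|_{O\theta}$. Squaring (7) and adding the corresponding majorants, we obtain majorants for $M_n$ whose costs satisfy
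$$b_n\le8b_{\lfloor n/16\rfloor}+Cf(n),\qquad b_0=0.$$
By (6), $b_n\le Cf(n)\sum_{j\ge0}8^j16^{-7j/8}\le Cf(n)$.

**Lower bounds.** For the orthant with $d\ge42$, [BCG, Theorem 3.6] gives $\varepsilon_{\rm opt}^2\ge c_\rho\sigma^2f(d)$. Its proof uses priors of bounded support.

For $M_d$, map $\zeta\in\mathbb R^{\lfloor d/2\rfloor}$ to
$$\theta(\zeta)=R\cdot(1,1,2,2,3,3,\dots)+P_1^{\mathsf T}\zeta .$$
For $\zeta$ in a fixed bounded set and $R$ large, $\zeta\le0$ implies $\theta(\zeta)\in M_d$. For every $\zeta$, we have $\operatorname{dist}(\theta(\zeta),M_d)\ge\|\zeta_+\|$. The statistic $P_1y\sim N(\zeta,\sigma^2I)$ is sufficient for $\zeta$. Hence the orthant lower bound transfers to $M_d$.

Bounded $d$ is covered by $\varepsilon_{\rm opt}\ge\sigma\sqrt\ell$, which follows from (2) and Theorem 1. ∎

## 6. Proof of Theorem 5

Take $\sigma=1$ and write $\delta=\delta(K)$. We use the following facts.

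**(F1)** For a non-oblique pair, $\Pi_{C_2}x=\Pi_{C_1}x+\Pi_Kx$ with orthogonal summands (Zarantonello; see [WWG, Section 2.2]). Consequently
$$\sqrt{T(y)}=\|\Pi_Ky\|=\max_{v\in K,\ \|v\|\le1}\langle v,y\rangle.$$
Also, the points of $C_2$ at distance $t>0$ from $C_1$ are exactly the points $a+tu$ with $u\in S$ and $a\in C_1\cap u^\perp$.

**(F2)** For a closed convex cone $A$, the variable $\|\Pi_Ag\|^2$ has variance at most $4\delta(A)$. Its law is a mixture $\chi^2_N$, where $\mathbb EN=\delta(A)$ and $\operatorname{Var}N\le2\delta(A)$ ([MT]; [HSS, Lemma 2.4]).

**(F3)** A 1-Lipschitz function of $g$ has variance at most 1. Each of its one-sided deviations by $s$ from the mean has probability at most $e^{-s^2/2}$.

**(F4)** For $v\in A$ and $x\in\mathbb R^d$,
$$\max\{2\langle v,\Pi_Ax\rangle,\ 2\langle v,x\rangle+\|v\|^2\}\le\|\Pi_A(x+v)\|^2-\|\Pi_Ax\|^2\le2\langle v,\Pi_Ax\rangle+\|v\|^2 .$$

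A variant of (F4) appears in [WWG]. To prove it, note that $\|\Pi_Ax\|^2=\max_{p\in A}(2\langle p,x\rangle-\|p\|^2)$ is convex, with 2-Lipschitz gradient $2\Pi_Ax$. This gives the first lower bound and the upper bound. Choosing $p=\Pi_Ax+v$ at the point $x+v$ gives the second lower bound.

### Upper bound

Let $s=\sqrt{2\log(2/\rho)}\le2\sqrt\ell$, and reject when $\sqrt T\ge\sqrt\delta+s$. Since $C_1\subset K^*$, under the null we have $\sqrt T\le\|\Pi_Kg\|$. By (F3), $\alpha\le\rho/2$.

Under an alternative $a+tu$ as in (F1), the vector $a$ is orthogonal to $K_u$. Hence $\sqrt T\ge X:=\|\Pi_{K_u}(tu+g)\|$. By (F4),
$$\mathbb EX^2\ge\delta(K_u)+\max\{2tm_u,t^2\}.$$
We also have $(\sqrt\delta+2s+1)^2-\delta(K_u)\le CD_u$. So if $t$ exceeds a large universal multiple of $D_u/(m_u+\sqrt{D_u})$, then
$$\mathbb EX\ge\sqrt{\mathbb EX^2}-1\ge\sqrt\delta+2s.$$
By (F3), the type II error at this alternative is at most $\rho/2$.

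### Lower bound

If $\delta\le1000\ell$, then $D_u\le C\ell$ for every $u$. The bound $\varepsilon_{\rm GLR}\ge\varepsilon_{\rm opt}\ge\sqrt\ell$ then suffices. So assume $\delta>1000\ell$.

Fix $u\in S$. Write $D=D_u$, $m=m_u$, $U=\|\Pi_Kg\|^2$ and $V=\|\Pi_{K_u}g\|^2$. Note that $V\le U$.

**Claim.** There is a universal $\lambda\in(0,1/4]$ such that, for every real $b$,
$$\mathbb P(U\ge b)+\mathbb P(V<b-\lambda D)\ge1.4\rho.\tag{8}$$

*Proof of the claim.* Put $\Delta=\delta-\delta(K_u)$ and $B=\sqrt{\ell\delta}$, so that $D\le\Delta+2B$.

Suppose first that $\Delta\ge20B$. Then $\lambda D\le\Delta/2$. By (F2) and Chebyshev's inequality, each of $U$ and $V$ deviates from its mean by $\Delta/4$ or more with probability at most $64\delta/\Delta^2<1/4$. If $b\le\delta-\Delta/4$, the first term of (8) is at least $3/4$. Otherwise the second term is.

Suppose now that $\Delta<20B$. The left side of (8) is at least $\mathbb P(U\notin J)$, where $J=[b-\lambda D,b)$. By (F2), $U\sim\chi_N^2$ with
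$$\mathbb P(N\ge\delta/2)\ge1-8/\delta\ge0.98.$$
For $k\ge\delta/2$, the length of $J$ is at most $x\sqrt k$, where $x=32\lambda\sqrt\ell$.

By Stirling's formula and $\log(1+s)\ge s-s^2/2$ for $s\ge0$, the density $p_k$ of $\chi_k^2$ satisfies
$$p_k\le C/\sqrt k,\qquad p_k(k+z\sqrt k)\ge c\,e^{-z^2/4-z}/\sqrt k\quad(z\ge0).$$
In the coordinate $z$, the interval $J$ misses one of $[0,1]$ and $[x+2,x+3]$. Hence
$$\mathbb P(\chi_k^2\notin J)\ge\max\{1-Cx,\ ce^{-x^2}\}.$$

If $(32\lambda)^2\le1/2$, the second entry is at least $1.5e^{-\ell}=1.5\rho$ for all $\ell$ above a universal $\ell_0$. After decreasing $\lambda$, the first entry is at least $3/4\ge1.5\rho$ for all $\ell\le\ell_0$. Thus $\mathbb P(U\notin J)\ge0.98\cdot1.5\rho$, which proves the claim. ∎

Now put
$$t=\frac\lambda9\cdot\frac D{m+\sqrt D},\qquad Y=\|\Pi_{K_u}(tu+g)\|^2.$$
By (F3), $\langle u,\Pi_{K_u}g\rangle\le m+3\sqrt D$ outside an event of probability at most $e^{-9D/2}\le\rho/8$. When this bound holds, (F4) gives
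$$Y\le V+2tm+6t\sqrt D+t^2\le V+\lambda D.$$
Combining this with (8), for every $b$,
$$\mathbb P(U\ge b)+\mathbb P(Y<b)\ge1.25\rho.\tag{9}$$

Choose $a$ in the relative interior of $C_1\cap u^\perp$. Every $v\in K$ defines a nonpositive linear functional on this cone. Such a functional vanishes at $a$ only if it vanishes on the whole cone. Thus $K\cap a^\perp=K_u$.

The points $Ra+tu$ with $R\ge0$ belong to $\Theta(t)$. By (F1) and compactness, $T(Ra+tu+g)$ decreases to $Y$ as $R\to\infty$. So the test with threshold $b$ has $\beta\ge\mathbb P(Y<b)$. The null point $0$ gives $\alpha\ge\mathbb P(U\ge b)$.

By (9), $\varepsilon_{\rm GLR}(\rho)\ge t$. Taking the supremum over $u$ completes the proof. ∎

## 7. Proof of Proposition 6

Let $\sigma=1$, $B=8/\rho$ and $n=\lceil17B^2\rceil$. Use coordinates $(x,t,s,z)\in\mathbb R^n\times\mathbb R\times\mathbb R\times\mathbb R^k$, where $k=d-n-2$. Put $L(x,t)=t+\|x\|/\sqrt n$ and
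$$C_1=\{L(x,t)\le0,\ \|z\|\le s\},\qquad C_2=\{\|z\|+t_+\le s\}.$$

Let $f(x,t)$ be the distance from $(x,t)$ to $\{L\le0\}$. Then $f\le L_+\le\sqrt2f$, and $\operatorname{dist}(\theta,C_1)=f(\theta)$ for $\theta\in C_2$. The inclusions $\{t\le0,\|z\|\le s\}\subset C_2\subset\{\|z\|\le s\}$ give
$$f(y)^2-(y_t)_+^2\le T(y)\le f(y)^2 .$$

**Level $\rho$.** By Markov's inequality, $|L(y)-L(\theta)|\le|g_t|+\|g_x\|/\sqrt n\le B$ except with probability at most $\rho/4$. By the inequalities of Anderson and Chebyshev, $\|y_x\|\ge\sqrt n/2$ except with probability at most $\rho/4$.

Under the null, the first event gives $T\le B^2$.

Suppose $\theta\in\Theta(6B^2)$ and both events hold. Then $L(y)\ge5B^2$. If $y_t\le3B^2$, we get $T\ge(25/2-9)B^4$. If $y_t>3B^2$, then
$$T\ge\min_{x'}\big\{\|y_x-x'\|^2+2y_t\|x'\|/\sqrt n\big\}\ge\min\{n/16,\ y_t/2\}.$$
The last step distinguishes whether or not $\|x'\|\le\sqrt n/4$.

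In both cases $T\ge17B^2/16$. Using this value as the threshold shows $\varepsilon_{\rm GLR}(\rho)\le6B^2$.

**Level $\rho'$.** Let $h=\sqrt k/10$ and $\theta=(0,h,h,0)\in\Theta(h)$. The event
$$|g_t|\le h,\qquad|g_s|\le h,\qquad\|g_z\|\ge6h$$
is independent of $g_x$, and has probability at least $1/2$ for large $k$. On this event, $a:=(\|y_z\|-y_s)/2\ge y_t\ge0$. Hence the vector
$$v=\big(0,\ y_t,\ -a,\ a\,y_z/\|y_z\|\big)$$
belongs to $C_2^*$. It satisfies $\langle v,y\rangle=\|v\|^2$, so $\operatorname{dist}(y,C_2)\ge\|v\|$. Also $y-v-(g_x,0,0,0)\in C_1$, so $\operatorname{dist}^2(y,C_1)\le\|v\|^2+\|g_x\|^2$. Therefore $T\le\|g_x\|^2$.

It follows that every threshold $b\ge1$ has $\beta\ge\frac12\mathbb P(\chi_n^2<1)$.

At the null points $(0,0,R,0)$, we have $T=f(g)^2\ge(g_t)_+^2$ with probability tending to one as $R\to\infty$. So every threshold $b<1$ has $\alpha\ge\mathbb P(g_t\ge1)$.

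Choose $\rho'>0$ smaller than both bounds. It depends only on $\rho$, and $\varepsilon_{\rm GLR}(\rho')\ge h\ge\sqrt d/20$ for large $d$. ∎

## References

[APV] P. Abdalla, G. Paouris, R. Vershynin. On the geometry of Gaussian mean shift detection. arXiv:2611.14264, 2026.

[B] V. Bargmann. On a Hilbert space of analytic functions and an associated integral transform, I. *Comm. Pure Appl. Math.* 14, 1961.

[BCG] G. Blanchard, A. Carpentier, M. Gutzeit. Minimax Euclidean separation rates for testing convex hypotheses in $\mathbb R^d$. *Electron. J. Stat.* 12, 2018. arXiv:1702.03760.

[HSS] Q. Han, B. Sen, Y. Shen. High dimensional asymptotics of likelihood ratio tests in the Gaussian sequence model under convex constraints. *Ann. Statist.* 50, 2022. arXiv:2010.03145.

[IS] Yu. Ingster, I. Suslina. *Nonparametric Goodness-of-Fit Testing Under Gaussian Models.* Springer, 2003.

[J] S. Janson. On hypercontractivity for multipliers on orthogonal polynomials. *Ark. Mat.* 21, 1983.

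[JN] A. Juditsky, A. Nemirovski. On nonparametric tests of positivity/monotonicity/convexity. *Ann. Statist.* 30, 2002.

[MT] M. McCoy, J. Tropp. From Steiner formulas for cones to concentration of intrinsic volumes. *Discrete Comput. Geom.* 51, 2014.

[N] M. Neykov. Signal detection with quadratically convex orthosymmetric constraints. Preprint, 2023.

[T] M. Talagrand. Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.* 6, 1996.

[WWG] Y. Wei, M. Wainwright, A. Guntuboyina. The geometry of hypothesis testing over convex cones: generalized likelihood tests and minimax radii. arXiv:1703.06810; *Ann. Statist.* 47, 2019.

Statements and numbering quoted from [BCG], [HSS] and [WWG] refer to the arXiv versions.
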